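\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\In}{\operatorname{in}}
\newcommand{\Out}{\operatorname{out}}
\newcommand{\eps}{\varepsilon}

\title{Zeta functions and natural boundaries for singular-hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ruelle zeta function of an isolated singular-hyperbolic set of a $C^\infty$ flow. We prove that it always extends meromorphically to the half-plane $\re s>0$. Nothing is assumed about transitivity, the number of singularities or the regularity of the stable foliation. For generic three-dimensional flows we prove that the imaginary axis is a natural boundary whenever the set is connected and attracting, has dense closed orbits and contains one singularity. Thus the continuation to the whole plane, asked for by Smale and known for hyperbolic sets, fails for generic Lorenz attractors, and $\re s>0$ is the exact domain of their zeta function.
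\end{abstract}

\section{Introduction}

Singular-hyperbolic sets are the invariant sets modelled on the Lorenz attractor. They carry a contracting bundle and a complementary bundle on which area is expanded, and their regular orbits may accumulate on singularities. Morales, Pacifico and Pujals \cite{MPP} proved that every robustly transitive singular set of a three-dimensional flow is of this kind, up to reversing time. A basic problem is to decide how much of Smale's theory of hyperbolic sets remains true for them. Morales and Pacifico \cite{MP} studied this problem for the decomposition into homoclinic classes. We study it for the zeta function
$$
\zeta_\Lambda(s)=\prod_{\gamma\subset\Lambda}\big(1-e^{-sT_\gamma}\big)^{-1},
$$
where $\gamma$ runs over the periodic orbits of the set $\Lambda$ and $T_\gamma$ is the least period. Smale \cite{Sm} asked whether the zeta function of an Axiom A flow has a meromorphic continuation. After the work of Ruelle, Rugh and Fried on analytic flows \cite{R,Ru,F}, and that of Giulietti--Liverani--Pollicott and Dyatlov--Zworski on smooth Anosov flows \cite{GLP,DZ}, the answer was completed by Dyatlov and Guillarmou.

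\begin{prop}[\cite{DG}]\label{hyp}
If $\Lambda$ is a hyperbolic basic set of a $C^\infty$ flow, then $\zeta_\Lambda$ extends meromorphically to $\mathbb C$.
\end{prop}

We determine what becomes of this statement for singular-hyperbolic sets. The continuation always exists up to the imaginary axis, and for generic Lorenz attractors it goes no further.

We now give the definitions. Let $X$ be a $C^\infty$ vector field on a closed manifold $M$, with flow $X_t$. A compact invariant set $\Lambda$ is \emph{isolated} if $\Lambda=\bigcap_{t\in\R}X_t(U)$ for a compact neighborhood $U$ of $\Lambda$. It is \emph{attracting} if the intersection can be taken over $t>0$. We call $\Lambda$ \emph{singular-hyperbolic} if its singularities, if any, are hyperbolic and there is a continuous invariant splitting $T_\Lambda M=E^s\oplus E^c$, with $\dim E^c=2$, such that for some $C,\lambda>0$, all $x\in\Lambda$ and all $t>0$:
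\begin{enumerate}
\item $\|DX_t|E^s_x\|\le Ce^{-\lambda t}$;
\item $\|DX_t|E^s_x\|\cdot\|DX_{-t}|E^c_{X_t(x)}\|\le Ce^{-\lambda t}$;
\item $|\det(DX_t|E^c_x)|\ge C^{-1}e^{\lambda t}$.
\end{enumerate}
The dimension of $M$ is arbitrary in our first result.

\begin{maintheorem}\label{A}
Let $\Lambda$ be an isolated singular-hyperbolic set of a $C^\infty$ flow. Then $\zeta_\Lambda(s)$ converges for $\re s$ large and extends meromorphically to the half-plane $\re s>0$.
\end{maintheorem}

The \emph{homoclinic class} of a hyperbolic periodic orbit is the closure of the union of the periodic orbits homoclinically related to it. It was asked in \cite{MP} whether a singular-hyperbolic attracting set contains only finitely many classes. The proof of Theorem \ref{A} shows that finitely many classes account for all the exponential growth above any given rate.

\begin{clly}\label{tame}
Let $\Lambda$ be as in Theorem \ref{A} and let $\eta>0$. There are finitely many homoclinic classes such that the number of periodic orbits of $\Lambda$ of period at most $t$ lying in none of them is $O(e^{\eta t})$.
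\end{clly}

Our second result concerns the sets considered in \cite{MP}. A property is \emph{generic} if it holds on a residual set of vector fields in the $C^\infty$ topology. The imaginary axis is a \emph{natural boundary} for $\zeta_\Lambda$ if this function extends meromorphically across none of its points.

\begin{maintheorem}\label{B}
For a generic $C^\infty$ flow on a closed three-manifold, the imaginary axis is a natural boundary for the zeta function of every singular-hyperbolic set $\Lambda$ such that
\begin{enumerate}
\item $\Lambda$ is connected;
\item $\Lambda$ is attracting;
\item the periodic orbits are dense in $\Lambda$;
\item $\Lambda$ contains exactly one singularity.
\end{enumerate}
\end{maintheorem}

The geometric Lorenz attractors, and by Tucker's theorem \cite{T} the attractor of the Lorenz equations at the classical parameters, are robustly transitive singular-hyperbolic attractors with one singularity. Such attractors have dense periodic orbits \cite{AP}. This gives the following.

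\begin{clly}
The zeta function of the classical Lorenz attractor is meromorphic on $\re s>0$. For a generic small $C^\infty$ perturbation of the Lorenz equations, or of a geometric Lorenz flow, this half-plane is the maximal domain of meromorphy.
\end{clly}

Some comments on earlier work are in order. Recent results on periodic orbits of singular flows concern their order of growth \cite{PYYZ} and the thermodynamic formalism \cite{LL,PYY}. The paper \cite{PYY} also gives an ergodic spectral decomposition for singular star flows, in the spirit of Corollary \ref{tame}. A stronger finiteness statement is asserted in \cite{LA}; we do not use it. If the flow reduces to a suspension over an interval map, with a roof $r$ such that $e^{-sr}$ has bounded variation, the half-plane $\re s>0$ is the one suggested by the theorem of Baladi and Keller \cite{BK}. In general the stable foliation is only H\"older \cite{AM}, and H\"older regularity gives only a strip, even over a subshift of finite type \cite{Po}. Natural boundaries are known for the discrete zeta functions of $\beta$-transformations \cite{FLP}, where an explicit formula is available. To our knowledge neither Theorem \ref{A} nor a natural boundary for a Lorenz attractor was known. We do not decide whether the classical parameter itself has a natural boundary, and we do not treat $\dim E^c>2$.

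The proofs go as follows. After passing close to a singularity, an orbit has a short unstable manifold and needs time to recover. We measure this by a function $A$ along the orbit, and we cut periodic orbits at cross-sections where $A$ is not small. The cuts are random, with smooth probabilities, so they create no discontinuities. Proposition \ref{count} shows that the segments on which $A$ stays small have arbitrarily small exponential growth rate. This is the reason for the half-plane $\re s>0$. The cut orbits are described by countably many hyperbolic maps, and Theorem \ref{det} shows that their dynamical determinants are entire.

For Theorem \ref{B} we unfold a homoclinic loop. A periodic orbit of large period $T$ is born. Theorem \ref{loop} shows that, for small $\re s>0$, the zeta function is multiplied by $1+e^{-sT}$ up to smaller terms. This is incompatible with a uniformly bounded continuation across the axis, and Baire's theorem finishes the proof.

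Several tools are borrowed. The rescaled Poincar\'e maps are Liao's (see \cite{GY,WW}). The cutting times are a version of hyperbolic times \cite{Al}, and the separation of a part with small entropy follows Hofbauer \cite{H}. Theorem \ref{det} is a variant of theorems of Kitaev \cite{K} and Baladi--Tsujii \cite{BT}, and we use the decomposition of \cite{BT} into a triangular and a smoothing part.

\section{Preliminary results}

Let $\Lambda$ be as in Theorem \ref{A}, with isolating neighborhood $U$. Embed $M$ in some $\R^{d+1}$. Extend $X$ to a tubular neighborhood so that the new flow covers the old one and contracts the normal fibres at a high rate. This adds the normal bundle to $E^s$ and changes neither $\Lambda$ nor its periodic orbits. So we work in $\R^{d+1}$.

We fix $K$ large and $\lambda_0>0$ small, depending only on $X$ and $\Lambda$, with $\|DX\|\le K$. The letter $C$ denotes constants that may depend on the parameters already chosen, but not on the orbit or on its length.

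For a regular orbit $x_u=X_u(x)$ put $\nu_u=|X(x_u)|$. Then $\log\nu_u$ is $K$-Lipschitz. Since the singularities are hyperbolic, each periodic orbit of $\Lambda$ has a point with $\nu\ge1/C$. The $E^s$-component of $X$ is bounded and invariant on $\Lambda$, so it vanishes and $X\in E^c$.

At a regular point of $\Lambda$ let $N=X^\perp$, let $N^u=E^c\cap N$, and let $N^s$ be the orthogonal projection of $E^s$ to $N$. The angle between $N^u$ and $N^s$ is bounded below. For $v\le u$ let $\psi_{v,u}:N_{x_v}\to N_{x_u}$ be $DX_{u-v}$ followed by the orthogonal projection and by multiplication by $\nu_v/\nu_u$. It preserves the splitting. Let $\Jac(v,u)$ be the Jacobian of $DX_{u-v}|E^c_{x_v}$. Using $X\in E^c$ and the domination we get
\begin{equation}\label{lin}
\begin{aligned}
J(v,u)&:=\|\psi_{v,u}|N^u\|=\Jac(v,u)\,\nu_v^2/\nu_u^2,\\
\|\psi_{v,u}|N^s\|&\le Ce^{-\lambda_0(u-v)}\min\{1,J(v,u)\}.
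\end{aligned}
\end{equation}

Fix $\eps\in(0,\lambda_0/4)$. There is a smooth function $j:\R^{d+1}\to[\lambda_0,K]$ such that, along the orbits of $\Lambda$,
\begin{equation}\label{j}
C^{-1}e^{\eps(u-v)}\le\Jac(v,u)\,e^{-\int_v^uj}\le Ce^{3\eps(u-v)}.
\end{equation}
Here $\int_v^uj$ means $\int_v^uj(x_w)\,dw$. Indeed, for $t_0$ large the continuous function $j_0=t_0^{-1}\log\Jac(0,t_0)$ is at least $2\lambda_0$ on $\Lambda$, and $\int_v^uj_0=\log\Jac(v,u)+O(1)$. Take $j$ with $|j-j_0+2\eps|<\eps$ on $\Lambda$.

\begin{defi}
For a regular orbit segment $(x_u)_{0\le u\le t}$ put
$$
A_u=\min_{0\le v\le u}\nu_v^2\,e^{\int_v^uj},\qquad r_u=A_u/\nu_u^2\in(0,1].
$$
For a periodic orbit the minimum is taken over all $v\le u$.
\end{defi}

The function $\log A_u$ is $2K$-Lipschitz.

\begin{lemma}\label{dich}
Along orbits of $\Lambda$ the map $(r_v/r_u)\psi_{v,u}$ expands $N^u$ by at least $C^{-1}e^{\eps(u-v)}$, and its norm on $N^s$ is at most $Ce^{-\eps(u-v)}$.
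\end{lemma}

\begin{proof}
The first assertion follows from $A_u\le A_ve^{\int_v^uj}$, \eqref{lin} and \eqref{j}. For the second, either $A_u=A_ve^{\int_v^uj}$, and we put $w=v$, or $A_u=\nu_w^2e^{\int_w^uj}$ for some $w\in[v,u]$. In both cases $r_v/r_u\le Ce^{3\eps(u-w)}/J(w,u)$. By \eqref{lin}, applied on $[v,w]$ and on $[w,u]$, we have $\|\psi_{v,u}|N^s\|\le Ce^{-\lambda_0(u-v)}J(w,u)$. Multiply the two bounds.
\end{proof}

Divide a segment of $\Lambda$ by times $0=u_0<\dots<u_m=t$ with gaps in $[1/2,1]$, using one step if $t<1/2$. We write $\nu_i,r_i$ for $\nu_{u_i},r_{u_i}$. On the normal disc at $x_{u_i}$ use the coordinate $y\mapsto x_{u_i}+\nu_iy$, $y\in N$. The fields $y\mapsto X(x_u+\nu_uy)/\nu_u$ have unit length at $0$ and uniformly bounded derivatives. Hence the Poincar\'e maps $f_i$ between consecutive discs, and their flight times, are defined on a ball of uniform radius and have uniformly bounded derivatives of every order. Moreover $f_i(0)=0$ and $Df_i(0)=\psi_{u_i,u_{i+1}}$.

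A \emph{chain} is a sequence with $y_{i+1}=f_i(y_i)$ and $|y_i|\le\delta$. It represents a nearby orbit segment, which lies in $U$ if $\delta$ is small.

\begin{prop}\label{shadow}
There are $\delta,\delta'>0$, depending on $\eps$ but not on the orbit, with the following properties.
\begin{enumerate}
\item For $z\in N^s_{x_0}$ and $\xi\in N^u_{x_t}$ with $|z|\le\delta'$ and $|\xi|\le\delta'r_m$, there is exactly one chain with $y_0^s=z$ and $y_m^u=\xi$. The vectors $y_i/r_i$ are smooth functions of $(\xi/r_m,z)$, with uniformly bounded derivatives of every order. The total flight time is $t+O(|z|+|\xi|/r_m)$.
\item Along a periodic orbit, the only periodic chain is $y_i=0$.
\item Suppose that the orbit is periodic, that $\|X'-X\|_{C^2}\le a$, and that $h=a/\min_ir_i\nu_i$ is small. Then the orbit continues to a periodic orbit of $X'$, depending continuously on $X'$, with $|y_i|\le Chr_i$. Each flight time changes by $O(h)$.
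\end{enumerate}
\end{prop}

\begin{proof}
The ratios $r_i/r_{i+1}$ are bounded above and below, and $r_i\le1$. So the maps $\tilde f_i(y)=f_i(r_iy)/r_{i+1}$ have uniformly bounded derivatives. By Lemma \ref{dich} their linear parts form an exponential dichotomy with uniform constants. The linearized boundary value problem therefore has a uniformly bounded inverse in the supremum norm. The implicit function theorem gives the existence and smoothness in (1).

The difference of two chains satisfies a linear recurrence with matrices $Df_i(0)+O(\delta)$. In the variables $y_i/r_i$ this is an $O(\delta)$ perturbation of the dichotomy, hence a dichotomy with rate $\eps/2$. This gives the uniqueness in (1), statement (2), and the bound
$$
|y_i|\le Cr_i\big(e^{-\eps u_i/2}|z|+e^{-\eps(t-u_i)/2}|\xi|/r_m\big).
$$
Summing over $i$ gives the estimate of the flight time.

In (3), the Poincar\'e maps of $X'$ between the same discs differ from the $f_i$ by $O(a/\nu_i)$ in $C^1$. So the $\tilde f_i$ change by $O(h)$, and the implicit function theorem applies to periodic sequences.
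\end{proof}

Two segments of duration $t$ are \emph{close} if $|x_u-x'_u|\le\delta_1\nu_u$ for $0\le u\le t$. We choose $\delta_1$ so small that a segment close to $x$ defines a chain along $x$, even after both are prolonged by a time $2$. By (2), two periodic orbits coincide if they are close during one period and their periods differ by at most $\delta_1$. With Gronwall's inequality this gives
\begin{equation}\label{exp}
\#\{\gamma\subset\Lambda:T_\gamma\le t\}\le Ce^{Ct}.
\end{equation}

\begin{prop}\label{count}
Let $\eta>0$. If $\eps$ is small enough, there is $R_1$ such that the following holds for all large $t$. The segments of $\Lambda$ of duration $t$ with
$$
\nu_0\ge e^{-2Kt}\qquad\text{and}\qquad A_u\le1/R_1\ \text{ for all }u\in[0,t]
$$
can be divided into at most $e^{\eta t}$ classes of mutually close segments.
\end{prop}

\begin{proof}
We first count two special kinds of segments of duration $\ell$. In both cases $\nu_0$ is prescribed up to a factor $2$.

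\smallskip
\emph{(a) There is $\rho>0$ such that the segments in $\Lambda\cap\{\nu\le\rho\}$ form at most $Ce^{\eps\ell}$ classes.}

Let $\sigma$ be a singularity and $B=DX(\sigma)|E^c_\sigma$. Consider the orbits of the planar flow $e^{uB}$, of duration $T$, whose initial vector has a prescribed length up to a constant factor. They form at most $CT^C$ classes of relative width $\delta_1/C$. If the eigenvalues of $B$ are real and distinct, one sees this by recording, for each eigencoordinate, its sign and its logarithm up to a small constant, or else that it is below a small multiple of $e^{-2KT}$ times the length. Otherwise $\|e^{uB}\|\,\|e^{-uB}\|\le CT^2$, and it suffices to record the initial vector with polynomial precision.

Fix $T$ with $CT^C\le e^{\eps T}$. As $x\in\Lambda$ tends to $\sigma$, the direction of $x-\sigma$ approaches $E^c_\sigma$, because $X(x)\in E^c_x$. So for $\rho$ small the orbits in (a) follow planar orbits for a time $T$ with arbitrarily small relative error. Cut the segment into pieces of duration at most $T$. The class of each piece determines $\nu$ at its end up to a factor $2$, and (a) follows.

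\smallskip
\emph{(b) The segments with $\tilde r_u:=\nu_0^2e^{\int_0^uj}/\nu_u^2\le e^{3K}$ for all $u$ form at most $Ce^{5(d+1)\eps\ell}$ classes.}

By \eqref{lin} and \eqref{j}, the norm of $(\tilde r_v/\tilde r_u)\psi_{v,u}$ is at most $Ce^{3\eps(u-v)}$. For small $\delta$, an $O(\delta)$ perturbation of this cocycle has norm at most $Ce^{4\eps(u-v)}$. Hence an orbit starting at distance $\kappa\nu_0$ from $x_0$ satisfies $|y_i|\le C\kappa e^{4\eps\ell}$ for as long as it defines a chain. Its accumulated time shift is at most $C(\ell+1)\kappa e^{4\eps\ell}$. So it is close to $x$ if $\kappa=e^{-5\eps\ell}/C$. The possible initial points are covered by $C\kappa^{-d-1}$ balls of radius $\kappa\nu_0/2$. This proves (b).

\smallskip
Now take a segment as in the statement, with $R_1$ large, and put $t_0=t$. Given $t_i>0$, let $v_i\in[0,t_i]$ realize the minimum in the definition of $A_{t_i}$. Then $\nu_{v_i}^2\le1/R_1$, and
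$$
\nu_{v_i}^2e^{\int_{v_i}^uj}\le\nu_u^2\qquad(v_i\le u\le t_i).
$$
Let $t_{i+1}$ be the last time before $v_i$ at which $\nu=e^{-K}\rho$, or $t_{i+1}=0$ if there is none. If $t_{i+1}>0$ then $v_i-t_{i+1}\ge L$, where $L\to\infty$ as $R_1\to\infty$. So the process stops after at most $1+t/L$ steps.

Replace the intermediate times by their integer parts. The segment is now a concatenation of at most $2+2t/L$ pieces, alternately of types (a) and (b). There are $O(t)$ choices for $\nu_0$ up to a factor $2$. For given division times, the number of classes is therefore at most $t\,C^{1+t/L}e^{5(d+1)\eps t}$, with $C$ independent of $R_1$. The number of choices of division times grows at an exponential rate that tends to $0$ as $L\to\infty$. Choose $\eps$ small and then $R_1$ large.
\end{proof}

\section{Countable systems of hyperbolic maps}

Give $\R\times\R^{d-1}$ the norm $\max\{|\xi|,|z|\}$, and let $Q$ be its unit ball. Consider a directed graph with finitely many vertices and countably many edges. Each edge $e$ carries a smooth map $\Phi_e=(H_e,G_e):Q\to3Q$ and a smooth matrix-valued function $W_e$ supported in the interior of $Q$. Put
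$$
\In_e(\xi,z)=(H_e(\xi,z),z),\qquad\Out_e(\xi,z)=(\xi,G_e(\xi,z)).
$$
The edge represents the map $F_e=\Out_e\circ\In_e^{-1}$, parametrized by the final unstable coordinate $\xi$ and the initial stable coordinate $z$.

For a closed path $e_1,\dots,e_n$ define $\Phi$ on $Q^n$ by
$$
\Phi\big((\xi_i,z_i)_i\big)=\big(H_{e_{i+1}}(\xi_{i+1},z_{i+1}),\,G_{e_{i-1}}(\xi_{i-1},z_{i-1})\big)_i,
$$
with indices modulo $n$. Its fixed points are the periodic orbits along the path. Put
$$
b_n=\sum\frac{\tr(W_{e_n}\cdots W_{e_1})}{\det(I-D\Phi)},
$$
where the sum runs over the closed paths of length $n$ and the fixed points of $\Phi$.

\begin{thm}\label{det}
Suppose that
\begin{enumerate}
\item the $\Phi_e$ are $\theta$-Lipschitz for some $\theta<1$, and are bounded in every $C^k$ uniformly in $e$;
\item $\In_e$ and $\Out_e$ are embeddings;
\item $\sum_e\|W_e\|_{C^k}<\infty$ for every $k$.
\end{enumerate}
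Then $D(\tau)=\exp(-\sum_nb_n\tau^n/n)$ extends to an entire function. On each disc it is bounded in terms of the radius, the dimensions, the number of vertices and the bounds in (1) and (3). If the $W_e$ depend holomorphically on a parameter, with locally uniform bounds in (3), then so does $D$.
\end{thm}

\begin{proof}
Each $\Phi$ has at most one fixed point, and $\det(I-D\Phi)\ge(1-\theta)^{nd}$. So the series defining $b_n$ converges absolutely. By Vitali's theorem it suffices to prove the bound on discs when there are finitely many edges. The last assertion follows from this bound too.

Attach to each vertex a copy of the torus $\R^d/20\mathbb Z^d$. For vector-valued functions on these tori define $L=\sum_eL_e$, where
$$
(L_ef)\circ\Out_e=|\det\partial_zG_e|^{-1}\,W_e\cdot f\circ\In_e
$$
and $L_ef=0$ outside $\Out_e(Q)$. Here $f$ is read on the source of $e$, and $L_ef$ lives on its target.

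Let $\|f\|$ be the supremum of $\int|f(g(z),z)|\,dz$ over all vertices and all $1$-Lipschitz graphs $\xi=g(z)$. We claim that $L$ is bounded in this norm. If two points of $Q$ are sent by $\Out_e$ to one such graph, their differences satisfy $|\Delta\xi|\le\theta\max\{|\Delta\xi|,|\Delta z|\}$. Hence $|\Delta\xi|,|\Delta H_e|\le\theta|\Delta z|$. So $F_e^{-1}$ sends the graph into another $1$-Lipschitz graph. The Jacobian of $F_e$ between them, in the coordinate $z$, is at most $|\det\partial_zG_e|/(1-\theta)$. Thus $\|L\|\le(1-\theta)^{-1}\sum_e\sup|W_e|$.

For a frequency $k=(k_\xi,k_z)$ put $|k|=|k_\xi|+|k_z|$ and $E(k)=|k_\xi|-|k_z|$. Up to a constant factor, the Fourier matrix element of $L_e$ from $k$ to $k'$ is
$$
\int_QW_e\exp i\big(k_\xi H_e+k_z\cdot z-k'_\xi\xi-k'_z\cdot G_e\big)\,d\xi\,dz.
$$
The gradient of the phase has dual norm at least
$$
|k'_\xi|+|k_z|-\theta(|k_\xi|+|k'_z|)=\tfrac{1-\theta}2(|k|+|k'|)-\tfrac{1+\theta}2\big(E(k)-E(k')\big).
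$$
Put $c=(1-\theta)/4$. Let $L_0$ consist of the matrix elements of $L$ with
\begin{equation}\label{tri}
E(k)-E(k')\ge c\,(1+|k|+|k'|),
\end{equation}
and let $L_1=L-L_0$. For the elements of $L_1$ the gradient is at least $c(|k|+|k'|-1)$. Integration by parts shows that they are $O((1+|k|+|k'|)^{-N})$ for every $N$. In particular $L_1$ is bounded, and so is $L_0$.

Let $\Pi$ be the Fourier multiplier $\chi(k/m)$, where $\chi$ is smooth, compactly supported and equal to $1$ near $0$. It has finite rank. It is a convolution with a kernel bounded in $L^1$, so $\|\Pi\|\le C$ uniformly in $m$. By \eqref{tri}, $\Pi L_0$ is nilpotent on the range of $\Pi$. Hence, on this range,
$$
\det(I-\tau\Pi L)=\det(I-\tau B),\qquad B=(I-\tau\Pi L_0)^{-1}\Pi L_1.
$$
The matrix elements of $(\Pi L_0)^n$ are at most $C^n$. Each step satisfying \eqref{tri} decreases $E$ by at least $c(1+|E|)$. So the element from $k$ to $k'$ vanishes unless $n\le C\log(2+|k|+|k'|)$. Therefore, for $\tau$ in a given disc, the elements of $(I-\tau\Pi L_0)^{-1}$ are at most $(2+|k|+|k'|)^{N_0}$ for some $N_0$. The element of $B$ from $k$ to $k'$ is then $O((1+|k'|)^{N_0}(1+|k|)^{-N})$ for every $N$. After conjugation by the diagonal matrix $(1+|k|)^{N_0+d+1}$, the absolute values of the elements of $B$ have bounded sum. Thus $\det(I-\tau\Pi L)$ is bounded on the disc, uniformly in $m$.

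Finally, if $\phi_m$ is the kernel of $\Pi$, then
$$
\tr(\Pi L)^n=\sum_{e_1,\dots,e_n}\int_{Q^n}\tr(W_{e_n}\cdots W_{e_1})\prod_i\phi_m(\In_{e_{i+1}}-\Out_{e_i}).
$$
Up to signs and the order of the coordinates, the arguments of the kernels are the components of $I-\Phi$, which is an embedding. Since $\phi_m$ is an approximate identity, this trace tends to $b_n$ as $m\to\infty$. So the Taylor coefficients of $\det(I-\tau\Pi L)$ tend to those of $D$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{A} and Corollary \ref{tame}}

Fix $\eta>0$. Take $\eps$ and $R_1$ from Proposition \ref{count}, applied with $\eta/2$, and put $R=e^{2K+1}R_1$.

Choose a finite disjoint union $\Sigma$ of compact discs transverse to $X$, and a smooth function $q_0:\Sigma\to[0,1]$ supported in their interiors, with the following property. Every point of $\Lambda$ with $\nu^2\ge1/R$ reaches the interior of $\{q_0=1\}$ at some time in $(0,1)$. Let $t_*\in(0,1)$ be a lower bound for the time between two crossings of $\Sigma$. Choose $\vartheta\in(0,t_*)$ with $3K\vartheta<\log2$ and $(3K+1)\vartheta<\lambda_0t_*$. Let $\alpha:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\vartheta,\infty)$.

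Suppose that a segment starts on $\Sigma$ and crosses it at a time $u>0$. Define
$$
q(u)=q_0(x_u)\,\alpha\Big(\int_0^u\alpha\big(\omega(v,u)\big)\,dv\Big),\qquad\omega(v,u)=\log(R\nu_v^2)+\int_v^uj.
$$
For a periodic orbit the integral in $v$ is taken over $(-\infty,u]$. We regard $q(u)$ as the probability of cutting the orbit at time $u$.

\begin{lemma}\label{renew}
\begin{enumerate}
\item If $A_u\ge e/R$, then $q(u)=q_0(x_u)$.
\item If $q(u)>0$, then $A_u\ge1/(2R)$, and the times $v\le u$ contribute nothing to the integral defining $q(u')$ at any later crossing $u'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\min_v\omega(v,u)=\log(RA_u)$, which gives (1). If $q(u)>0$, the set of $v$ with $\omega(v,u)\le0$ has measure less than $\vartheta$. Since $\omega$ is $3K$-Lipschitz in $v$, we get $\omega(v,u)\ge-3K\vartheta$ for all $v\le u$. Hence $A_u\ge1/(2R)$, and $\omega(v,u')\ge-3K\vartheta+\lambda_0t_*>\vartheta$.
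\end{proof}

A \emph{block} is an orbit segment from $\Sigma$ to $\Sigma$. If $t$ is its duration, its \emph{weight} is $q(t)\prod_{0<u<t}(1-q(u))$, the product being taken over the crossings. Let
$$
z_n(s)=\sum(\text{product of the weights})\;e^{-s\,(\text{total duration})},
$$
where the sum runs over the closed sequences of $n$ consecutive blocks in $\Lambda$. For a periodic orbit $\gamma$ put $\pi_\gamma=\prod(1-q(u))$, over the crossings in one period.

By Lemma \ref{renew}(2), in a closed sequence of positive weight the values of $q$ computed in the blocks agree with those computed on the periodic orbit. Conversely, cutting a periodic orbit at crossings with $q>0$ gives blocks with the same values of $q$. Run $m$ times around $\gamma$ and cut independently at each crossing with probability $q$. A closed sequence is a set of cuts with one distinguished cut, modulo the $m$ deck transformations. So this $m$-fold orbit contributes
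$$
\frac nm\,\mathbb P(\text{exactly $n$ cuts})\,e^{-smT_\gamma}
$$
to $z_n(s)$. The probability of no cut is $\pi_\gamma^m$. Summing, we obtain for $\re s$ large
\begin{equation}\label{factor}
\zeta_\Lambda(s)=Z(1,s)\,\zeta_\infty(s),
\end{equation}
where
$$
Z(\tau,s)=\exp\sum_{n\ge1}\frac{\tau^n}nz_n(s),\qquad\zeta_\infty(s)=\prod_\gamma\big(1-\pi_\gamma e^{-sT_\gamma}\big)^{-1}.
$$

Next we arrange the blocks in a graph. Averaging along orbits gives continuous Euclidean norms on $N^u$ and $N^s$, over the regular part of $\Lambda$, for which the derivative of the Poincar\'e map over any time $t$ expands $N^u$ and contracts $N^s$ by at least $e^{\lambda_0t/2}$. For $N^u$ one averages the area $|v|\,|X|$ in backward time. For $N^s$ one averages the length in forward time. We identify $T\Sigma$ with $N$ along $X$.

Cover $\Lambda\cap\operatorname{supp}q_0$ by finitely many boxes in $\Sigma$ of a common small radius. Each is centered at a point of $\Lambda$ and has coordinates $(\xi,z)\in Q$ adapted to the splitting and to the norms at its center. These boxes are the vertices. Choose smooth functions $\chi_b\ge0$, supported in the interiors of the boxes, with $\sum_b\chi_b^2=1$ near $\Lambda\cap\operatorname{supp}q_0$.

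Take a block of $\Lambda$ of positive weight, and boxes $b,b'$ with $\chi_b(x_0)\chi_{b'}(x_t)\ne0$. By Lemma \ref{renew}, $r_t\ge1/C$. Proposition \ref{shadow}(1) extends the block to a family of blocks, parametrized by the final unstable and the initial stable coordinate in a ball of uniform size. The other two coordinates are functions of these, with uniformly bounded derivatives. In coordinates adapted at $x_0$ and $x_t$, their derivative at the given block is block diagonal, of norm at most $e^{-\lambda_0t_*/2}$.

If the boxes are small enough, their coordinates are close to these adapted ones, up to scaling. We then get a family parametrized by $Q$, with a map $\Phi_e$ satisfying (1) of Theorem \ref{det}. The duration varies by less than $t_*$ in the family. So a member is determined by either of its end points, and (2) of Theorem \ref{det} holds. Two families from $b$ to $b'$ that share a block coincide, by local uniqueness and the connectedness of $Q$. The distinct families are the edges from $b$ to $b'$. Let $t_e$ be the duration of one block of $\Lambda$ of positive weight in $e$.

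\begin{lemma}\label{few}
The number of edges with $t_e\le t$, and the number of periodic orbits with $\pi_\gamma>0$ and $T_\gamma\le t$, are $O(e^{\eta t})$.
\end{lemma}

\begin{proof}
Suppose that $A_u>1/R_1$ at some time $u$. Then $\nu_u^2>1/R$, so the orbit meets $\{q_0=1\}$ at a time $u'\in(u,u+1)$. There $A_{u'}>e/R$, hence $q(u')=1$. It follows that $A_u\le1/R_1$ on $[0,t-1]$ for a block of positive weight and duration $t$. The same bound holds at all times on a periodic orbit with $\pi_\gamma>0$.

Consider blocks of positive weight with durations in $[t,t+\delta_1]$ and with given boxes $b,b'$. Apply Proposition \ref{count} on $[0,t-1]$. If two such blocks are in the same class, the second defines a chain along the first. By the uniqueness in Proposition \ref{shadow}(1) they belong to the same edge.

Start a periodic orbit at a time where $A=\nu^2$. Such a time exists, because the minimum defining $A$ is attained. The function $A$ of the segment then agrees with that of the periodic orbit, and $\nu_0\ge e^{-KT_\gamma}/C$. Two orbits with periods in $[t,t+\delta_1]$ and in the same class coincide by Proposition \ref{shadow}(2). Summing over the intervals of length $\delta_1$ gives the lemma.
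\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{A}:}
By Lemma \ref{few}, $\zeta_\infty$ is holomorphic and has no zeros on $\re s>\eta$. It remains to continue $Z(1,s)$.

Let $e$ be an edge from $b$ to $b'$. On $Q$, let $T_e$ be the duration of the block, and let $w_e$ be its weight multiplied by $\chi_b(\In_e)\chi_{b'}(\Out_e)$. For $0\le l\le d$ put
$$
W_e^l=w_e\,e^{-sT_e}\,\partial_\xi H_e\cdot\textstyle\bigwedge^lDF_e.
$$
The graph of $DF_e$ is parametrized both by $\In_e$ and by $(\xi,z)$, and the change of parameter has Jacobian $\partial_\xi H_e$. Comparing Pl\"ucker coordinates, we see that the entries of $\partial_\xi H_e\cdot\bigwedge^lDF_e$ are minors of $D\Phi_e$, up to sign. So their derivatives are uniformly bounded.

The function $w_e$ is smooth, since crossings appear or disappear only where $q_0$ vanishes. By Proposition \ref{shadow}(1), the derivatives in $(\xi,z)$ of $T_e$, of the crossing times, of $\log\nu_v$ and of $j(x_v)$ are bounded by polynomials in $t_e$. The weight is a product of at most $1+t_e/t_*$ factors with values in $[0,1]$. Therefore
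$$
\|W_e^l\|_{C^k}\le C_k(1+t_e)^{C_k}e^{-t_e\re s},
$$
locally uniformly in $s$. By Lemma \ref{few}, hypothesis (3) of Theorem \ref{det} holds for $\re s>\eta$. We get functions $D_l(\tau,s)$, entire in $\tau$ and holomorphic for $\re s>\eta$, with traces $b_n^l$.

Consider the fixed point of a closed path, and put $P=DF_{e_n}\cdots DF_{e_1}$. Then
$$
\det(I-D\Phi)=-\det(I-P)\prod_i\partial_\xi H_{e_i}.
$$
Indeed, up to a universal sign the left side is the Jacobian of $(\In_{e_{i+1}}-\Out_{e_i})_i$. Taking the points $\In_{e_i}$ as variables divides it by $\prod_i\partial_\xi H_{e_i}$ and leaves a cyclic block matrix with determinant $\pm\det(I-P)$. The sign is read off from the case in which all $D\Phi_{e_i}$ are diagonal.

A fixed point with nonzero weight is a closed sequence of blocks in $U$, hence in $\Lambda$. Conversely, a closed sequence of positive weight, with a choice of boxes at which the $\chi_b$ do not vanish, arises from exactly one closed path. Since $\sum_l(-1)^l\tr\bigwedge^lP=\det(I-P)$ and $\sum_b\chi_b^2=1$, we obtain $\sum_l(-1)^lb_n^l=-z_n$. Hence
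\begin{equation}\label{quot}
Z=Z^+/Z^-,\qquad Z^+=\prod_{l\text{ even}}D_l,\qquad Z^-=\prod_{l\text{ odd}}D_l.
\end{equation}
Each $D_l(1,s)$ tends to $1$ as $s\to+\infty$, so it is not identically zero. By \eqref{factor}, $\zeta_\Lambda$ is meromorphic on $\re s>\eta$. Since $\eta>0$ is arbitrary, the theorem is proved.\qed

\medskip\noindent{\bf Proof of Corollary \ref{tame}:}
If $\pi_\gamma<1$, then $\gamma$ has a crossing with $q>0$, and there $r\ge1/C$. By Lemma \ref{dich} and the stable manifold theorem for the maps $\tilde f_i$, its stable and unstable manifolds at that crossing have uniform size. Two such orbits with nearby crossings are homoclinically related. So these orbits lie in finitely many classes. The other orbits are counted by Lemma \ref{few}.\qed

\begin{rmk}\label{unif}
The maximal invariant set in $U$ varies upper semicontinuously with the field, and its splitting varies continuously. Hence the same $j$, $\delta$, $R$, $\Sigma$, $q_0$ and boxes serve for all fields in a $C^2$ neighborhood of $X$. The bound \eqref{exp} is uniform on this neighborhood. All the estimates above are uniform along a smooth family of fields through $X$, for small values of the parameter.
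\end{rmk}

\section{Singular-hyperbolic sets with a homoclinic loop}

From now on $M$ is a three-manifold. A singularity is \emph{Lorenz-like} if its eigenvalues are real and satisfy $\lambda_2<\lambda_3<0<-\lambda_3<\lambda_1$. The two branches of its unstable manifold are its \emph{separatrices}. A separatrix contained in the stable manifold is a \emph{loop}. In this section we prove the following.

\begin{thm}\label{loop}
Let $\Lambda$ be a singular-hyperbolic set of $X^0$, isolated in $U$. Suppose that $\Lambda$ has exactly one singularity $\sigma$, that $\sigma$ is Lorenz-like, and that $\Lambda$ contains a loop $\Gamma$. There are a smooth family $X^a$, $a\ge0$, numbers $T_a\to\infty$ as $a\to0$, and $s_0>0$ with the following property. Let $\zeta_a$ be the zeta function of the maximal invariant set $\Lambda_a$ of $X^a$ in $U$. For every $s_1\in(0,s_0)$ there is a sequence $a\to0$ along which
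$$
e^{sT_a}\Big(\frac{\zeta_a(s)}{\zeta_0(s)}-1\Big)\longrightarrow1
$$
locally uniformly on the complement of a discrete subset of the strip $s_1<\re s<s_0$.
\end{thm}

Put $\lambda=-\lambda_3$ and $\ell=\lambda^{-1}\log(1/a)$. Let $X^a=X^0+aY$, where $Y$ is supported in a small flow box at a regular point of $\Gamma$ and splits $\Gamma$ with nonzero speed. If the second separatrix is also a loop, we take the flow box disjoint from it.

We use Shilnikov's theorem \cite{Sh}, \cite[Chapter 13]{SSTC}. It applies to a loop of a Lorenz-like singularity that is not contained in the strong stable manifold, and along which the center-unstable manifold is transverse to the stable manifold. Both conditions hold for a loop in $\Lambda$. Indeed $X\in E^c$, the center-unstable manifold is tangent to $E^c$ along the loop, and the stable manifold is tangent to $E^s\oplus\R X$.

The theorem says that some neighborhood of the loop contains no periodic orbit of $X^0$. After replacing $Y$ by $-Y$ if necessary, this neighborhood contains exactly one periodic orbit $\gamma_a$ of $X^a$ for small $a>0$. This orbit runs once along $\Gamma$, and its period is $T_a=(1+o(1))\ell$.

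Fix $\beta>0$ such that
$$
\Big(1+\frac\lambda{2K}\Big)(1-\beta)>1+\beta,\qquad10K\beta<\lambda,\qquad12\lambda_1\beta<\lambda,
$$
and put $s_0=\beta\lambda/6$. Given $s_1$, carry out the construction of Section 4 with $\eta=\beta s_1/4$ and $\eps<\beta\lambda/20$, for all $X^a$ at once (Remark \ref{unif}).

Let $O$ be a small neighborhood of $\sigma$, disjoint from the support of $Y$, whose boundary is transverse to the local invariant manifolds. We choose it so that each loop of $X^0$ leaves and enters it once. A \emph{passage} is a maximal time interval $[v_0,v_1]$ spent in $O$, and we write $p=v_1-v_0$. By \eqref{j} at $\sigma$, we may assume $|j-(\lambda_1-\lambda)|\le4\eps$ on $O$. For orbits of $\Lambda_a$ and $v_0\le v\le u\le v_1$ we have the usual estimates near a saddle:
\begin{gather}
C^{-1}e^{-(\lambda+\eps)(u-v)}\le\nu_u/\nu_v\le Ce^{(\lambda_1+\eps)(u-v)},\label{p1}\\
\nu_v\le C\big(e^{-(\lambda-\eps)(v-v_0)}+e^{-(\lambda_1-\eps)(v_1-v)}\big).\label{p2}
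\end{gather}
The first uses $X^a\in E^c$. Moreover the entrance and exit points are within $Ce^{-(\lambda-\eps)p}$ of the local stable and unstable manifolds, respectively.

\begin{lemma}\label{passage}
Let $\gamma$ be a periodic orbit in $\Lambda_a$.
\begin{enumerate}
\item If all its passages last at most $p$, then $r_u\nu_u\ge C^{-1}e^{-(\lambda+5\eps)p}$ for all $u$.
\item If $[v_0,v_1]$ is a passage of duration $p$, then $q=0$ at every crossing in the interval $[v_0+C,\ v_1+\lambda p/(2K)-C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $r_u\nu_u=\min_v\nu_v^2e^{\int_v^uj}/\nu_u$. The terms with $x_v\notin O$ are at least $1/C$. Suppose that $v$ lies in a passage $[v_0,v_1]$. For $u\le v_1$, \eqref{p1} gives
$$
\nu_v\cdot\frac{\nu_v}{\nu_u}\,e^{\int_v^uj}\ge C^{-1}e^{-(\lambda+\eps)(v-v_0)}e^{-(\lambda+5\eps)(u-v)}.
$$
For $u>v_1$ the term is at least $1/C$ times its value at $u=v_1$. This proves (1).

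For (2), let $v$ be the time at which the two terms in \eqref{p2} are equal. Bounding $\nu_v^2$ by a constant times their product, we get
$$
\nu_v^2e^{\int_v^{v_1}j}\le Ce^{-(\lambda-5\eps)p}\le Ce^{-\lambda p/2}.
$$
So $A_u\le Ce^{-\lambda p/2+K\max\{0,u-v_1\}}$ for $u\ge v$. For $v_0\le u\le v$ we have $A_u\le\nu_u^2\le Ce^{-2(\lambda-\eps)(u-v_0)}$. Thus $A_u<1/(2R)$ on the stated interval, and Lemma \ref{renew} applies.
\end{proof}

The orbit $\gamma_a$ has a passage of duration $T_a-O(1)$. So (2) gives $\pi_{\gamma_a}=1$ for small $a$.

Call a periodic orbit of $X^0$ or $X^a$ \emph{shallow} if all its passages last at most $(1-\beta)\ell$. For such an orbit, (1) gives $r_u\nu_u\ge a^{1-\beta/2}$. By Proposition \ref{shadow}(3) it continues along the whole family between $X^0$ and $X^a$, with relative displacement and time distortion $O(a^{\beta/2})$. Only times $v\ge u-C\ell$ contribute to $q(u)$, because $\nu\ge a$ and $j\ge\lambda_0$. Therefore
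\begin{equation}\label{dq}
\text{each $q(u)$ changes by }O(\ell^2a^{\beta/2})\text{ under this continuation.}
\end{equation}

\begin{lemma}\label{only}
There is a sequence $a\to0$ along which $\gamma_a$ is the only periodic orbit of $\Lambda_0$ or $\Lambda_a$ that has period at most $(1+\beta)\ell$ and is not shallow.
\end{lemma}

\begin{proof}
Parametrize the separatrices of $X^0$ by the time since their first exit from $O$. If the second one is not a loop, it lies outside $O$ at some times $t_k\to\infty$, and we choose the values of $a$ with $4\beta\ell=t_k$. If it is a loop, any sequence will do.

Let $\gamma$ be an orbit as in the statement. It has a passage longer than $(1-\beta)\ell$, and the rest of it lasts less than $2\beta\ell$. It leaves this passage within $a^{3/4}$ of a separatrix, and enters it within $a^{3/4}$ of the local stable manifold. By Gronwall's inequality and $10K\beta<\lambda$, in between it stays within $a^{1/2}$ of that separatrix of $X^0$. So the separatrix comes within $2a^{1/2}$ of the local stable manifold by the time $2\beta\ell$. It therefore has a passage that starts before $3\beta\ell$ and lasts at least $\lambda\ell/(3\lambda_1)>4\beta\ell$. By the choice of $a$, the separatrix is a loop.

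Then $\gamma$ follows this loop and returns to $O$ after a bounded time, within $Ca^{3/4}$ of the local stable manifold. The ensuing passage lasts more than $2\beta\ell$, so it is the long one. Hence $\gamma$ lies in a small neighborhood of the loop. The field $X^0$ has no periodic orbit near either loop, and $X^a=X^0$ near the second one. So $\gamma=\gamma_a$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{loop}:}
Let $a$ run through the sequence of Lemma \ref{only}, and let $s$ lie in a compact subset of the strip. Put $\epsilon_a=e^{-(1+\beta/2)\ell\re s}$. By the choice of $s_0$ and $\eta$,
$$
a^{\beta/3}\le\epsilon_a,\qquad e^{-(\re s-\eta)(1+\beta)\ell}\le\epsilon_a.
$$
We compare the two factors of \eqref{factor} for $X^a$ and $X^0$.

Consider first $\zeta_\infty$. Pair every shallow orbit of either field, with $\pi_\gamma>0$ and period at most $(1+\beta)\ell$, with its continuation for the other field. Continuation along the family is unique, so the pairs are disjoint. By \eqref{dq} and Lemma \ref{few}, the paired orbits change $\log\zeta_\infty$ by $O(a^{\beta/3})$. The orbit $\gamma_a$ is not paired, since $X^0$ has no periodic orbit near $\Gamma$. By Lemma \ref{only}, all other unpaired orbits with $\pi_\gamma>0$ have period greater than $(1+\beta)\ell$. By Lemma \ref{few} they contribute $O(\epsilon_a)$. Hence
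\begin{equation}\label{c1}
\zeta_{\infty,a}/\zeta_{\infty,0}=(1-e^{-sT_a})^{-1}\,(1+O(\epsilon_a)).
\end{equation}

Consider now $z_n$. Take a closed sequence of $n$ blocks of positive weight, for either field, all of duration at most $(1+\beta)\ell$. By Lemma \ref{passage}(2) and the first condition on $\beta$, its orbit is shallow. Pair it with its continuation. By \eqref{dq}, the two terms of $z_n$ differ by at most $C^na^{\beta/3}e^{-T\re s}$, where $T$ is the total duration.

Every closed sequence of positive weight comes from a closed path of edges, and each path carries at most one sequence. So Lemma \ref{few} shows that the numbers $e^{-T\re s}$ sum to at most $C^n$. It also shows that the sequences with a block longer than $(1+\beta)\ell$ contribute at most $C^n\epsilon_a$. Therefore
$$
|z_{n,a}(s)-z_{n,0}(s)|\le C^n\epsilon_a\qquad(n\ge1).
$$

With the notation of \eqref{quot}, the entire function $Z_a^+Z_0^--Z_0^+Z_a^-$ of $\tau$ is thus $O(\epsilon_a)$ on a fixed small circle. By Theorem \ref{det} it is bounded on every large circle, uniformly in $a$. Hadamard's three circles theorem shows that its value at $\tau=1$ is $O(\epsilon_a^\kappa)$ for every $\kappa<1$.

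The functions $Z_a^-(1,\cdot)$ form a normal family on $\re s>\eta$, and they are uniformly near $1$ for $s$ large. Passing to a subsequence, we may assume that they converge to a function that is not identically zero. Away from its zeros and those of $Z_0^\pm(1,\cdot)$,
\begin{equation}\label{c2}
Z_a(1,s)/Z_0(1,s)=1+O(\epsilon_a^\kappa).
\end{equation}
Choose $\kappa$ with $\kappa(1+\beta/2)>1$. Since $T_a=(1+o(1))\ell$, we have $\epsilon_a^\kappa=o(|e^{-sT_a}|)$. The theorem follows from \eqref{c1} and \eqref{c2}.\qed

\section{Proof of Theorem \ref{B}}

We first create a loop by a $C^\infty$-small perturbation. For geometric Lorenz attractors this is part of the connecting lemma of Shi, Tian and Wang \cite{STW}.

\begin{lemma}\label{connect}
Let $\Lambda$ satisfy (1)--(4) of Theorem \ref{B} for $X$, and let $U$ be an isolating neighborhood. Then $X$ is a $C^\infty$ limit of fields having a loop in $U$.
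\end{lemma}

\begin{proof}
By \cite[Theorem 2.3 and Lemma 2.5]{MP}, the singularity $\sigma$ is Lorenz-like, its strong stable manifold meets $\Lambda$ only at $\sigma$, and the unstable manifold of every periodic orbit of $\Lambda$ meets $W^s(\sigma)$. These intersections are transverse. By the inclination lemma, $W^s(\sigma)$ accumulates in the $C^1$ sense on the local stable manifold of every periodic point. Away from $\sigma$ these local manifolds have uniform size, and the periodic points are dense.

Fix a small box around $\sigma$, with its entrance and exit cross-sections. By the above, for small $\delta_2>0$ there are finitely many compact discs in $W^s(\sigma)$ with the following property. Every arc of length $\delta_2$ near $\Lambda$ and outside the box, which is nearly tangent to $E^c$ and uniformly transverse to $X$, passes from one side of one of the discs to the other. The discs persist for nearby fields, and vary continuously.

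Assume that $X$ has no loop. Take a small flow box around a point of a separatrix, so small that the return time to it is very long. Let $Y$ be a bump function in this flow box times a unit vector in the direction $N^u$ at its center. Normalize the bump so that its integral across the flow box is at most $1$ on every orbit and equals $1$ on the separatrix. Let $S(a,t)$ be the continuation of the separatrix for $X^a=X+aY$, with $0\le a\le a_0$. Since $\Lambda$ is attracting, it lies in the maximal invariant set of $X^a$ in $U$ if $a_0$ is small.

The vector $w=\partial_aS$ satisfies $\dot w=DX^aw+Y$. Each crossing of the flow box adds to it a vector of norm at most $2$. The first crossing adds one whose $N^u$-component is at least $1/2$. Between crossings, the $E^s$-component $w^s$ is strongly contracted and the area $|w^c\wedge X^a|$ is strongly expanded. Hence, after the first crossing and uniformly in $a$,
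\begin{equation}\label{grow}
|w^s|\le C,\qquad|w^c\wedge X^a|\ge C^{-1}e^{\lambda_0t/2}.
\end{equation}

Suppose that no $a\in[0,a_0]$ gives a loop. Consider arcs $a\mapsto S(a,t(a))$, $a\in[0,a_0]$, with $t(a)$ smooth, that lie in cross-sections outside the interior of the box around $\sigma$. An arc shorter than $\delta_2$ can be carried by the flow to a later arc, with $\min t$ increased by a definite amount. This is clear away from $\sigma$. An arc that approaches $\sigma$ does so through an entrance section. There it misses the local stable manifold, so all of it leaves the box through the same exit section.

By \eqref{grow}, we eventually reach an arc of length at least $\delta_2$. If $a_0$ is small, $\min t$ is then large, and \eqref{grow} shows that the arc is nearly tangent to $E^c$. So it passes from one side of one of our discs to the other. By the intermediate value theorem, $S(a,t(a))$ lies in the continuation of that disc for some $a$. This is a loop, a contradiction.
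\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{B}:}
Let $U$ run over a countable family of compact sets that contains arbitrarily small neighborhoods of every compact set. Consider the open sets $\mathcal U$ of fields $X$ on which the following holds. The maximal invariant set in $U$ lies in the interior of $U$, it is singular-hyperbolic, it has exactly one singularity, this singularity is Lorenz-like, and \eqref{exp} is uniform. For each $U$, countably many such $\mathcal U$ cover all of them. Write $\zeta_X$ for the zeta function of this set.

There is $s_*=s_*(\mathcal U)>1$ such that $\zeta_X$ converges on $\re s>s_*$ and depends continuously on $X\in\mathcal U$ there. Indeed, the tails of the product are uniformly small by \eqref{exp}. The orbits of bounded period are hyperbolic and stay away from the singularity, so they vary continuously.

For rational $t_0$ and $b>0$, let $\Omega$ be the rectangle
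$$
-b<\re s<s_*+1,\qquad|\operatorname{Im}s-t_0|<b.
$$
For $m\in\mathbb N$, let $\mathcal F=\mathcal F(U,\mathcal U,\Omega,m)$ be the set of $X\in\mathcal U$ for which there are holomorphic functions $f,g$ on $\Omega$ with
$$
|f|,|g|\le1,\qquad|g(s_*+\tfrac12+it_0)|\ge1/m,\qquad f=g\,\zeta_X\ \text{ on }\Omega\cap\{\re s>s_*\}.
$$
By Montel's theorem $\mathcal F$ is closed in $\mathcal U$, so its boundary in $\mathcal U$ is nowhere dense. The fields that lie in none of these countably many boundaries form a residual set.

Let $X$ belong to this residual set, and let $\Lambda$ satisfy (1)--(4). Suppose that $\zeta_\Lambda$ extends meromorphically across a point of the imaginary axis. By Theorem \ref{A} it is then meromorphic near the closure of one of the rectangles $\Omega$. Multiplying by a polynomial to remove the poles, we see that $X$ belongs to some $\mathcal F$, with $U$ an isolating neighborhood of $\Lambda$. So $X$ lies in the interior of $\mathcal F$. By Lemma \ref{connect}, this interior contains a field $X^0$ with a loop.

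Let $X^a$, $T_a$ and $s_0$ be given by Theorem \ref{loop}. We may assume $s_0<1$. For small $a$ we have $X^a\in\mathcal F$, with functions $f_a,g_a$. Put $\Delta_a=f_ag_0-f_0g_a$. Then $|\Delta_a|\le2$ on $\Omega$, and
$$
\Delta_a=g_a\,g_0\,\zeta_0\cdot(\zeta_a/\zeta_0-1)\qquad\text{on }\Omega\cap\{\re s>0\}.
$$

Fix a closed disc $B$ in $\Omega\cap\{s_0/2<\re s<s_0\}$, and a closed disc $B'\subset\Omega$ centered at $it_0$ and disjoint from $B$. By the two constants theorem there is $c>0$ with the following property. If $T$ is large and $\Delta$ is holomorphic on $\Omega$, with $|\Delta|\le2$ on $\Omega$ and $|\Delta|\le e^{-s_0T/3}$ on $B$, then $|\Delta|\le2e^{-cT}$ on $B'$.

Choose $s_1>0$ smaller than $c$, than $s_0/2$ and than the radius of $B'$. Take the sequence given by Theorem \ref{loop}. Passing to a subsequence, we may assume that $g_a$ converges, and the limit is not identically zero. Then
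\begin{equation}\label{rate}
T_a^{-1}\log|\Delta_a(s)|\longrightarrow-\re s
\end{equation}
locally uniformly on $\Omega\cap\{s_1<\re s<s_0\}$, outside a discrete set. Apply this on a circle slightly larger than $\partial B$ that avoids the discrete set. The maximum principle gives $|\Delta_a|\le e^{-s_0T_a/3}$ on $B$. Hence $|\Delta_a|\le2e^{-cT_a}$ on $B'$. This contradicts \eqref{rate} at the points of $B'$, outside the discrete set, with $s_1<\re s<\min\{c,s_0\}$. The theorem is proved.\qed

\end{document}
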